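# The sharp threshold for constant solutions of a semilinear Neumann problem in a ball

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B$ be a ball in $\mathbb R^N$ and let $\lambda_2$ be its first positive Neumann eigenvalue. We study the positive solutions of $-\Delta u+\lambda u=u^{p-1}$ in $B$ with $\partial_\nu u=0$ on $\partial B$. In every dimension $N\ge2$, and for every exponent up to and including the critical one, we prove that the constant solution has least energy if and only if $\lambda(p-2)\le\lambda_2$. This confirms the threshold conjectured by Bonheure, Grumiau and Troestler and gives the sharp Sobolev interpolation inequality of the ball. In the disc for all $p>2$, and in dimensions 3 and 4 for $p\le 3$, we also prove that no other positive solution exists in this range.

*Keywords:* Neumann problem, least energy solutions, sharp Sobolev inequality, uniqueness, symmetry breaking, bifurcation.

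## 1. Introduction

Let $B$ be the unit ball of $\mathbb R^N$, $N\ge2$. We are concerned with the problem

$$
-\Delta u+\lambda u=u^{p-1},\quad u>0\ \text{ in }B,\qquad \partial_\nu u=0\ \text{ on }\partial B, \tag{$\mathcal P_{\lambda,p}$}
$$

where $\lambda>0$. Other balls reduce to this one by scaling. We call $p$ *admissible* if $2<p\le 2^*:=2N/(N-2)$ when $N\geq3$, and if $2<p<\infty$ when $N=2$. Norms $\|\cdot\|_p$ and means $\langle\cdot\rangle_B$ refer to the normalized Lebesgue measure of $B$.

Up to a factor, the *least energy solutions* are the positive minimizers of $(\|\nabla u\|_2^2+\lambda\|u\|_2^2)/\|u\|_p^2$. They exist and are smooth for all admissible $p$; see [18] for $p=2^*$.

The problem arises in models of chemotaxis and pattern formation, where one wants to know when the constant state $\lambda^{1/(p-2)}$ gives way to a pattern. For $p<2^*$, Lin, Ni and Takagi [15] proved that the constant is the only solution when $\lambda$ is small. It stops being a local minimizer once

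$$\mu:=\lambda(p-2)$$

exceeds the first positive Neumann eigenvalue $\lambda_2$ of $-\Delta$. On convex domains, Dolbeault and Kowalczyk [9] proved uniqueness for

$$\mu<(1-\theta)\lambda_2,\qquad \theta=\frac{(N-1)^2(p-1)}{N(N+2)+p-1}.$$

This range shrinks to nothing as $p\to2^*$. On the round sphere, by contrast, the first positive eigenvalue is known to be the exact threshold [4, 5].

Guided by numerical experiments, Bonheure, Grumiau and Troestler [6, Conjecture 6.1] conjectured three things for the ball and $p<2^*$:

- the constant has least energy exactly when $\mu\le\lambda_2$;
- it is then the only solution;
- for $\mu>\lambda_2$, the least energy solutions lie on the first bifurcating branch.

Our main result proves the first assertion in full and extends it to the critical exponent.

**Theorem 1.1.** *Let $N\ge2$ and let $p$ be admissible. If $\lambda(p-2)\le\lambda_2$, the constant is the only least energy solution of $(\mathcal P_{\lambda,p})$. If $\lambda(p-2)>\lambda_2$, it is not a least energy solution. Equivalently,*

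$$
\|\nabla u\|_2^2\ \ge\ \frac{\lambda_2}{p-2}\bigl(\|u\|_p^2-\|u\|_2^2\bigr)\qquad\text{for all }u\in H^1(B), \tag{1.1}
$$

*the constant $\lambda_2$ is optimal, and equality holds only for constant functions.*

The next theorem concerns all solutions, with no assumption on their energy or symmetry.

**Theorem 1.2.** *Assume either that $N=2$ and $p>2$, or that $N\in\{3,4\}$ and $2<p\le3$. Then $(\mathcal P_{\lambda,p})$ has a nonconstant solution if and only if $\lambda(p-2)>\lambda_2$.*

In particular, part (a) of [6, Conjecture 6.1] holds entirely in the disc. Theorem 1.2 cannot extend to all admissible exponents: for $N\in\{4,5,6\}$ and $p=2^*$, there are nonconstant radial solutions for small $\lambda$ [1].

We obtain the third assertion near the threshold.

**Corollary 1.3.** *Let $N\geq2$ and fix a subcritical $p>2$. The bifurcation at $\mu=\lambda_2$ is supercritical. For $\mu>\lambda_2$ close to $\lambda_2$, the least energy solution is unique up to rotations and lies on the bifurcating branch.*

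The proof of Theorem 1.1 starts from a Pohozaev identity for conformal vector fields, in the spirit of Kazdan and Warner [14]. On the ball, the eigenfunctions are not the conformal factors $x_i$, so the identity leaves a remainder. This remainder measures whether $u$ grows towards the boundary faster than the eigenfunction does. We control it by a pointwise bound when $p\le3$, and by a maximum principle with values in a cone when $p\ge3$.

For Theorem 1.2 in the disc, we adapt Lucia's isoperimetric argument [16] and the sphere covering method of Gui and Moradifam [11] to a power nonlinearity.

Section 2 contains the Pohozaev identity. Sections 3 and 4 treat $p\le 3$ and $p\ge3$. Theorem 1.2 is proved in Section 5. Section 6 deals with the first bifurcation and lists open questions.

## 2. Least energy solutions and a Pohozaev identity

From now on $p$ is admissible. Dividing $u$ by $\lambda^{1/(p-2)}$, we write the problem as

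$$
-\Delta u=f(u):=\lambda(u^{p-1}-u),\quad u>0\ \text{ in }B,\qquad \partial_\nu u=0\ \text{ on }\partial B. \tag{2.1}
$$

Thus $f(1)=0$ and $f'(1)=\mu$. We set $L=-\Delta-f'(u)$.

Let $r=|x|$ and $y=x_1/r$, and let $\langle\cdot\rangle$ be the mean over the sphere of radius $r$. For functions of $(r,y)$ on $\mathbb R^n$,

$$\Delta=\partial_r^2+\frac{n-1}r\partial_r-\frac{\mathcal A_n}{r^2},\qquad \mathcal A_n=-(1-y^2)\partial_y^2+(n-1)y\,\partial_y .$$

Write $\mathcal A=\mathcal A_N$. Then $\langle z\,\mathcal Av\rangle=\langle(1-y^2)z_yv_y\rangle$, and in particular

$$
(N-1)\langle y\,\Phi(u)\rangle=\langle(1-y^2)\Phi'(u)\,u_y\rangle. \tag{2.2}
$$

An eigenfunction for $\lambda_2$ is $\varphi=g(r)y$, where $g(r)=r^{1-N/2}J_{N/2}(\sqrt{\lambda_2}\,r)$. We have $g'(1)=0$ and $g,g'>0$ on $(0,1)$. Set $b=g'/g$ and $\beta=rb$. If $j_n$ are the positive zeros of $J_{N/2}$, its product formula gives

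$$\beta(r)=1-\sum_n\frac{2\lambda_2r^2}{j_n^2-\lambda_2r^2}.$$

Hence $\beta$ is analytic in $r^2$, $\beta(1)=0$, and on $(0,1]$

$$
\beta'<0,\qquad b\ge0,\qquad b'<0,\qquad (g/r)'<0. \tag{2.3}
$$

The equation for $g$ reads $b'+b^2+(N-1)b/r=(N-1)/r^2-\lambda_2$. Differentiating it, before or after multiplication by $r^2$, yields

$$
\Delta b+2bb'-\frac{N-1}{r^2}b=-\frac{2(N-1)}{r^3},\qquad \Delta\beta+\frac{2\beta\beta'}r=-2\lambda_2 . \tag{2.4}
$$

**Definition 2.1.** A solution of (2.1) is *monotone* if

- **(M1)** $u=u(r,y)$, with $u_y\ge0$ and $u_y\not\equiv0$;
- **(M2)** the first Dirichlet eigenvalue of $L$ in $B$ is positive.

Under (M1), write $u=U(x_1,|x|^2)$ with $U$ smooth. We regard $W:=u_y/r=\partial_1U(x_1,|x|^2)$ as a function on the unit ball of $\mathbb R^{N+2}$. Differentiating the equation and the boundary condition for $U$ in its first variable gives, on that ball,

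$$
-\Delta W=f'(u)W,\qquad \partial_rW+W=0\ \text{ for }r=1. \tag{2.5}
$$

By the strong maximum principle and Hopf's lemma, $W>0$ on the closed ball.

**Lemma 2.2.** *If (2.1) has a nonconstant least energy solution, then it has a monotone solution.*

*Proof.* Cap symmetrization preserves the distribution of a function and does not increase its Dirichlet integral. So there is a nonconstant least energy solution $u=u(r,y)$ with $u_y\ge0$. The form $Q(z)=\int_B|\nabla z|^2-f'(u)z^2$ is nonnegative whenever $\int_B u^{p-1}z=0$. A nonconstant radial solution has Morse index at least $N+1$ [6, Theorem 5.2]. Therefore (M1) holds.

The derivatives $u_i=\partial_{x_i}u$ satisfy $Lu_i=0$. As in [8],

$$\sum_iQ(u_i)=\frac12\int_{\partial B}\partial_r|\nabla u|^2=-\int_{\partial B}|\nabla u|^2<0 .$$

For $i\ge2$, the function $u_i$ is odd in $x_i$, so $Q(u_i)\ge0$. Hence $Q(u_1)<0$, and so $\int_Bu^{p-1}u_1\ne0$.

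Let $z>0$ be a first Dirichlet eigenfunction of $L$. There is $t\ne0$ such that $z+tu_1$ is orthogonal to $u^{p-1}$. Since $z$ and $u_1$ are $Q$-orthogonal, $Q(z)\ge-t^2Q(u_1)>0$. ∎

Set

$$m=\frac{N-2}2,\qquad \kappa=\frac{N-mp}{p-1}\ge0,\qquad H(u)=\frac m2u^2+\kappa u .$$

Let $F'=f$ and $\Theta=H'f-NF-\mu H$. Then

$$\Theta'(u)=(m-N)f+(mu+\kappa)(f'-\mu)=-\lambda(N-mp)(u-1)(u^{p-2}-1)\le0 .$$

By (2.2), a monotone solution therefore satisfies

$$
\langle y\,\Theta(u)\rangle\le0\quad\text{for all }r. \tag{2.6}
$$

**Lemma 2.3.** *If $u=u(r,y)$ solves (2.1), then for $0<\rho\le1$,*

$$
\rho\int_{\partial B_\rho}(1-y^2)u_ru_y=\int_{B_\rho}x_1\bigl[(\Delta+\mu)H(u)+\Theta(u)\bigr]. \tag{2.7}
$$

*Proof.* The field $Z=\frac12(\rho^2+|x|^2)e_1-x_1x$ is tangent to $\partial B_\rho$, where $Z\cdot\nabla u=\rho(1-y^2)u_y$. The symmetric part of $\nabla Z$ is $-x_1I$. Multiplying (2.1) by $Z\cdot\nabla u$ shows that the left side of (2.7) equals $\int_{B_\rho}x_1\bigl(m|\nabla u|^2-NF(u)\bigr)$. Finally, $m|\nabla u|^2=\Delta H(u)+H'(u)f(u)$. ∎

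## 3. Exponents $p\le3$

The key estimate says that $(u-1)/g$ increases along every radius.

**Lemma 3.1.** *If $\mu=\lambda_2$ and $u$ is a monotone solution, then $u_r>b\,(u-1)$ for $0<r<1$.*

*Proof.* Let $v=u-1$ and $P=x\cdot\nabla u-\beta v$. This function is smooth and vanishes on $\partial B$. We have

$$L(x\cdot\nabla u)=2f(u),\qquad L(\beta v)=\beta\bigl(f(u)-f'(u)v\bigr)-2\beta'u_r-v\Delta\beta .$$

Substituting $u_r=(P+\beta v)/r$ and using (2.4), we get

$$\Bigl(L-\frac{2\beta'}r\Bigr)P=2\bigl(f(u)-\lambda_2v\bigr)+\beta\bigl(f'(u)v-f(u)\bigr).$$

The function $f$ is strictly convex, with $f(1)=0$ and $f'(1)=\lambda_2$. So the right side is nonnegative and not identically zero. By (M2) and (2.3), the operator on the left satisfies the maximum principle. Hence $P>0$ in $B$. ∎

We next construct the weight with which (2.7) will be integrated. Let $\hat g=g/r$ and $\Delta_*=\partial_r^2+(N+1)r^{-1}\partial_r$. Then $\Delta(x_1A)=x_1\Delta_*A$ for radial $A$. In particular $\Delta_*\hat g=-\lambda_2\hat g$, and we also have $\hat g'(1)+\hat g(1)=0$.

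**Lemma 3.2.** *Let $N\ge3$. There is a smooth function $A$ of $r^2$ such that*

$$
\mathcal MA:=-m\Delta_*A-(N-1)bA'+2\lambda_2A=(m+2)\lambda_2\,\hat g,\qquad A'(1)+A(1)=0 . \tag{3.1}
$$

*It satisfies $0\le A\le\hat g$, and $A'<0$ on $(0,1)$.*

*Proof.* Since $m>0$ and $rb$ is analytic in $r^2$, the equation has a one-parameter family of solutions analytic in $r^2$. The homogeneous solution with value $1$ at the origin is positive and increasing, so the boundary condition can be met.

If $z$ is smooth in $r^2$, $\mathcal Mz\ge0$ and $z'(1)+z(1)=0$, then $z$ cannot have a negative minimum. This applies to $A$. It also applies to $\hat g-A$, because $\mathcal M(\hat g-A)=-(N-1)b\hat g'\ge0$.

Finally, $z=A'$ satisfies $z(0)=0$, $z(1)\le0$ and

$$-m\Delta_*z-(N-1)bz'+\Bigl(\frac{m(N+1)}{r^2}-(N-1)b'+2\lambda_2\Bigr)z=(m+2)\lambda_2\hat g'<0 .$$

By (2.3), $z$ has no nonnegative interior maximum. ∎

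**Proposition 3.3.** *If $N\ge3$, $p\le3$ and $\mu=\lambda_2$, there is no monotone solution.*

*Proof.* Suppose that $u$ is one, and set $v=u-1$ and $\xi=x_1A(r)$. Multiply (2.7) by $-A'(\rho)$ and integrate by parts in $\rho$, noting that both sides of (2.7) vanish at $\rho=1$. The functions $\xi$ and $H(u)$ satisfy the Neumann condition. Using (2.6), we obtain

$$I:=\int_B(-rA')(1-y^2)u_ru_y=\int_B\xi\bigl[(\Delta+\lambda_2)H(u)+\Theta(u)\bigr]\le\int_BH(u)\,(\Delta+\lambda_2)\xi .$$

Write $H(u)=H(1)+(m+\kappa)v+mv^2/2$. The constant contributes nothing, as $\xi$ is odd. Since $(\Delta+\lambda_2)\varphi=0$, the linear term satisfies

$$\int_Bv\,(\Delta+\lambda_2)\xi=\int_B(\varphi-\xi)\bigl(f(u)-\lambda_2v\bigr)\le\lambda_2(p-1)\int_Bx_1(\hat g-A)\frac{v^2}2 .$$

For the last inequality, observe that $f'$ is concave and $f''(1)=\lambda_2(p-1)$. Hence $f(u)-\lambda_2v-\lambda_2(p-1)v^2/2$ is a nonincreasing function of $u$. We then use (2.2) and $A\le\hat g$.

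Since $(m+\kappa)(p-1)=m+2$, equation (3.1) gives

$$I\le\int_Bx_1\frac{v^2}2\Bigl[m(\Delta_*+\lambda_2)A+(m+2)\lambda_2(\hat g-A)\Bigr]=(N-1)\int_B(-A')\,b\,x_1\frac{v^2}2 .$$

On the other hand, Lemma 3.1 and (2.2) give

$$I>\int_B(-rA')\,b\,(1-y^2)\,v\,u_y=(N-1)\int_B(-A')\,b\,x_1\frac{v^2}2 .$$

This is a contradiction. ∎

## 4. Exponents $p\ge3$

In this range $f'$ is convex, and one inequality in the preceding proof is reversed. We show instead that $\langle yH(u)\rangle/g$ is nondecreasing. The argument is related to Baernstein's star function method [2].

### 4.1. Invariant cones

For $z\in C^\infty[-1,1]$, let $z_e$ and $z_o$ be its even and odd parts. Consider the convex cones

$$
\begin{aligned}
K_0&=\{z:\ z\ge0,\ z'\ge0\},\\
K_1&=\{z:\ z\ge0\text{ on }[-1,1],\ \ z_e'\ge0\text{ and }z_o'\ge0\text{ on }[0,1]\},\\
K_2&=\{z\text{ odd}:\ z,z',z''\ge0\text{ on }[0,1]\}.
\end{aligned}
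$$

The *multipliers* of $K_0$ and of $K_1$ are their own elements. The multipliers of $K_2$ are the even nonnegative convex functions. Each cone is stable under multiplication by its multipliers, hence also by their exponentials.

The spherical heat semigroup $e^{-t\mathcal A_n}$ preserves parity and nonnegativity. For odd functions, it preserves nonnegativity on $[0,1]$. Since $\partial_y\mathcal A_n=(\mathcal A_{n+2}+n-1)\partial_y$, it preserves all three cones.

**Lemma 4.1.** *Let $K$ be one of these cones. Let $T=-\Delta+V(r)-c(r,y)$ have smooth coefficients, with $c(r,\cdot)+\lambda$ a multiplier of $K$ for every $r$.*

*(i) Consider $T$ on a ball of $\mathbb R^n$ with the boundary condition of (2.5), or on an annulus with Dirichlet conditions. Then $e^{-tT}$ preserves the set of functions $z$ such that $z(r,\cdot)$ lies in the $L^2$-closure of $K$ for a.e. $r$.*

*(ii) Assume that $T$ has positive first Dirichlet eigenvalue on $\{\varepsilon<r<1\}$. Let $P$ be smooth on the closed annulus. Suppose that, for all $z\in K$, we have $\langle z\,TP\rangle\ge0$ for every $r$, and $\langle zP\rangle\ge0$ for $r\in\{\varepsilon,1\}$. Then $\langle zP\rangle\ge0$ for all $z\in K$ and every $r$.*

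*Proof.* (i) The semigroup of the radial part of $-\Delta+V$ preserves positivity and acts on $r$ alone. It therefore preserves the set in question. So do $e^{-t\mathcal A_n/r^2}$ and multiplication by $e^{tc}$. The Trotter–Kato product formula for form sums [13] gives the claim.

(ii) Let $\chi(r)\ge0$ be smooth, let $z\in K$, and set $Z=T^{-1}(\chi z)=\int_0^\infty e^{-tT}(\chi z)\,dt$. By (i), $Z(r,\cdot)\in K$. As $Z$ vanishes on the boundary, its inward normal derivative lies in $K$ too. Green's formula gives

$$\int\chi zP=\int Z\,TP-\int_{\partial}P\,\partial_\nu Z\ge0 .\qquad∎$$

### 4.2. Growth towards the boundary

Let $p\ge3$ and let $u$ be a monotone solution. Set

$$c=f'(u),\qquad E=u_e,\qquad O=u_o,\qquad R=O_r-bO .$$

**Lemma 4.2.** *For $0<r\le1$:*

*(i) $u$ and $c$ are convex in $y$, and $O\in K_2$;*

*(ii) $\langle zu_r\rangle\ge0$ for all $z\in K_1$;*

*(iii) $\langle zR\rangle\ge0$ for all $z\in K_2$.*

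*Proof.* (i) By (2.5), $W$ is the first eigenfunction of $T=-\Delta-c$ in dimension $N+2$, with eigenvalue $0$. So it is a positive multiple of $\lim_{t\to\infty}e^{-tT}1$. Since $c+\lambda=\lambda(p-1)u^{p-2}\in K_0$, Lemma 4.1(i) gives $W\in K_0$. Thus $u$ is convex in $y$, and so is $c$, because $p\ge3$.

Positive nondecreasing convex functions belong to $K_1$. In particular $c+\lambda\in K_1$, and the same argument now gives $W\in K_1$. Hence $O_y=rW_e$ is nondecreasing on $[0,1]$.

(ii) Differentiating (2.1) in $r$ gives

$$
\Bigl(-\Delta+\frac{N-1}{r^2}-c\Bigr)u_r=\frac2{r^3}\mathcal Au . \tag{4.1}
$$

For $z\in K_1$, we have $\langle z\,\mathcal Au\rangle=\langle(1-y^2)(z_e'E_y+z_o'O_y)\rangle\ge0$.

By (M2), there is $h>0$ with $Lh=0$ in $B$ and $h=1$ on $\partial B$. As $r\to0$, $u_r$ converges uniformly to $W(0)y$, and $\langle zy\rangle\geq0$ for $z\in K_1$. So, for fixed $\theta>0$ and all small $\varepsilon$, Lemma 4.1(ii) applies to $u_r+\theta h$. Let $\varepsilon\to0$ and then $\theta\to0$.

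(iii) We combine the odd part of (4.1), the equation $-\Delta O=f(u)_o$ and (2.4). This gives

$$
\Bigl(-\Delta+\frac{N-1}{r^2}-2b'-c_e\Bigr)R=c_oE_r+b\bigl(c_eO-f(u)_o\bigr)+\frac2{r^3}(\mathcal A-N+1)O . \tag{4.2}
$$

Each term on the right pairs nonnegatively with every $z\in K_2$:

- The function $zc_o$ is even and belongs to $K_1$. So $\langle zc_oE_r\rangle=\langle zc_ou_r\rangle\ge0$ by (ii).
- For $y\ge0$, we have $c_eO\ge f(u)_o$. This is the trapezoid inequality for the convex function $f'$ on $[u(r,-y),u(r,y)]$.
- We have $\langle z(\mathcal A-N+1)O\rangle=\langle y^2(1-y^2)(z/y)_y(O/y)_y\rangle\ge0$, since $z$ and $O$ are odd and convex on $[0,1]$.

By (i), $c_e+\lambda$ is a multiplier of $K_2$. The operator $-\Delta-c_e$ is the average of $L$ and its reflection, so its first Dirichlet eigenvalue is positive. By (2.3), the same holds for the operator in (4.2) on every annulus.

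Let $h$ now solve $(-\Delta-c_e)h=0$ in $B$, with $h=x_1$ on $\partial B$. Then $h$ is odd in $x_1$, has the sign of $x_1$, and $\partial_1h(0)>0$ by Hopf's lemma. Since $O/x_1$ is smooth and even, $|R|\le Cr^2|y|$. Thus $R+\theta h$ has the sign of $y$ for $r=1$ and for small $r$. We conclude as in (ii). ∎

**Proposition 4.3.** *If $p\ge3$ and $\mu\le\lambda_2$, there is no monotone solution.*

*Proof.* Suppose that $u$ is one. Let $\Gamma(r)=\langle yH(u)\rangle=\langle y(mE+\kappa)O\rangle>0$. By Lemma 4.2,

$$
\Gamma'-b\Gamma=\langle y(mE+\kappa)R\rangle+m\langle yOE_r\rangle \tag{4.3}
$$

is a sum of two nonnegative terms. So $\Gamma/g$ is nondecreasing.

Testing the equation for $\varphi$ with $x_1$ gives $g(1)=\lambda_2\int_0^1g\,r^Ndr$. From (2.7) with $\rho=1$ and (2.6), we infer that

$$\Gamma(1)\le\mu\int_0^1\Gamma\,r^Ndr\le\frac{\mu}{\lambda_2}\,\Gamma(1).$$

Hence $\mu=\lambda_2$ and $\Gamma/g$ is constant. It remains to exclude this case.

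Both terms in (4.3) now vanish. For small $\theta>0$, we have $y(mE+\kappa-\theta)\in K_2$. It follows that $\langle yR\rangle\equiv0$.

Pair (4.2) with $y$. The left side equals $-\langle y(c_e+\lambda)R\rangle\le0$, while the three terms on the right are nonnegative. So $\langle yc_ou_r\rangle\equiv0$. Since $c_y>0$, for each $r$ and small $\theta>0$ we have $yc_o-\theta y^2\in K_1$. It follows that $\langle y^2u_r\rangle\equiv0$.

Finally, pair (4.1) with $y^2$ and use $\mathcal Ay^2=2Ny^2-2$. This gives

$$\frac4{r^3}\langle y(1-y^2)u_y\rangle=-\frac2{r^2}\langle u_r\rangle-\langle y^2(c+\lambda)u_r\rangle\le0 .$$

As $u_y$ is nondecreasing in $y$, it must be independent of $y$. Then $W$ is radial, and by (2.5) so is $c$. This contradicts $c_y>0$. ∎

*Proof of Theorem 1.1.* We postpone the case $N=2$, $p<3$ to Proposition 5.1, whose proof uses the present theorem only for $p=4$. In all other cases, Lemma 2.2 and Propositions 3.3 and 4.3 show that every least energy solution is constant when $\mu=\lambda_2$.

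This gives (1.1). If equality holds for some $u\neq0$, then $|u|$ is a minimizer, so $u$ is constant. The statement for $\mu<\lambda_2$ follows at once. For $\mu>\lambda_2$ and small $\varepsilon\neq0$, the function $1+\varepsilon\varphi$ has a smaller quotient than $1$. ∎

## 5. Uniqueness of the positive solution

For $\mu>\lambda_2$, least energy solutions are nonconstant. To prove Theorem 1.2, we must exclude nonconstant solutions for $\mu\le\lambda_2$.

### 5.1. Exponents $p\le3$

**Proposition 5.1.** *If $N\le4$, $2<p\le3$ and $\mu\le\lambda_2$, every solution of (2.1) is constant.*

*Proof.* Let $u$ be a nonconstant solution. Set $z=u-\langle u\rangle_B$, and define $\sigma>0$, $k$ and $\eta$ by

$$\langle z^2\rangle_B=\sigma^2,\qquad\langle z^3\rangle_B=k\sigma^2,\qquad\|\nabla u\|_2^2=\eta\lambda_2\sigma^2 .$$

As $f$ is strictly convex, $z$ is not an eigenfunction. So $\eta>1$.

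The Cauchy–Schwarz inequality gives $\langle z^4\rangle_B\ge\sigma^4+k^2\sigma^2$. Apply the strict form of (1.1), with exponent $4$, to $z+t$ with $t\in\mathbb R$. After squaring and expanding, we find

$$4(1-\eta)t^2+4kt+k^2<4\sigma^2\eta(1+\eta).$$

The choice $t=k/(2\eta-2)$ yields $\eta^2>1+k^2/(4\sigma^2)$.

Let $0<a_1<a_2$ be the nodes, and $1-\alpha$, $\alpha$ the weights, of the two-point Gauss quadrature for the distribution of $u$. This quadrature is exact for cubic polynomials. So $\sigma^2=\alpha(1-\alpha)(a_2-a_1)^2$ and $k=(1-2\alpha)(a_2-a_1)$, and the last inequality becomes

$$
4\alpha(1-\alpha)\,\eta^2>1 . \tag{5.1}
$$

By Hermite interpolation, the quadrature underestimates the mean of any function with nonnegative fourth derivative. Let $s=p-2\in(0,1]$ and $f_0(u)=(u^{1+s}-u)/s$, so that $f=\mu f_0$. Then $f_0^{(4)}\ge0$ and $(uf_0)^{(4)}\le0$. The equation gives $\langle f_0(u)\rangle_B=0$ and $\eta\sigma^2\le\langle zf_0(u)\rangle_B$. Therefore

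$$(1-\alpha)f_0(a_1)+\alpha f_0(a_2)\le0,\qquad \eta\le\frac{f_0(a_2)-f_0(a_1)}{a_2-a_1}.$$

Multiply both nodes by a common factor, at least $1$, so that the first inequality becomes an equality. The second one remains true. Now $a_1<1<a_2$, and

$$4\alpha(1-\alpha)\eta^2\le\frac{4|f_0(a_1)|f_0(a_2)}{(a_2-a_1)^2}=\frac{(1-a_1^s)(a_2^s-1)}{s^2\sinh^2\vartheta},\qquad\text{where } \frac{a_2}{a_1}=e^{2\vartheta}.$$

Since $a_2^s-a_1^s=a_2^s(1-a_1^s)+a_1^s(a_2^s-1)$, the arithmetic–geometric mean inequality bounds the last numerator by $\sinh^2(s\vartheta)\le s^2\sinh^2\vartheta$. This contradicts (5.1). ∎

### 5.2. An a priori estimate in the disc

For the rest of this section, $N=2$, $q=p-1\ge2$, and $u$ is a nonconstant solution with

$$\mu\le\lambda_2=(1.84118\ldots)^2<3.39 .$$

We shall prove that $u$ is monotone after a rotation, which contradicts Proposition 4.3.

The function $w=q(u-1)$ solves $-\Delta w=\mu G(w)$, where

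$$G(w)=(q+w)\,\ell(w),\qquad \ell(w)=\frac{(1+w/q)^{q-1}-1}{q-1}.$$

The function $G$ is convex, $G'=1+q\ell$, and $D:=1+G-G'=w\ell\ge0$. Its minimum is $-\gamma$, where

$$
\gamma=q^{-1/(q-1)}\le\frac q{q+2}. \tag{5.2}
$$

Indeed, $(q-1)\log(1+2/q)$ equals $\log q$ at $q=2$, and its derivative is at most $4/(q(q+2))\le1/q$.

Define $C(w)=e^w$ for $w\le0$ and $C(w)=1+G(w)$ for $w\ge0$, and let $\psi=\log C$. Young's inequality gives $G'\le(1+w/q)^q\le e^w$. Hence

$$
G'\le C'\le C\le1+G . \tag{5.3}
$$

For $w\ge0$, set $s=G/(1+G)$. Then $1-\psi'=ws/(q+w)$. So $\psi$ is of class $C^2$ and concave, with $0<\psi'\le1$. Let

$$X=\bigl\langle(1-\psi'(w))\,G(w)\bigr\rangle_B .$$

Testing the equation with $1$ and with $1-\psi'(w)$ gives $\langle G(w)\rangle_B=0$ and

$$
\int_BC(w)\le\pi,\qquad\int_B|\psi''(w)|\,|\nabla w|^2=\mu\pi X . \tag{5.4}
$$

**Lemma 5.2.** *We have $X\le0.089$. In particular, $\mu(1+2X)<4$.*

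*Proof.* *Step 1: a subset of $B$ of area $\pi a$ has relative perimeter at least $4\sqrt{a(1-a)}$.*

The isoperimetric sets of the disc are bounded by diameters or by circular arcs orthogonal to $\partial B$. An arc of opening $2\vartheta\in(0,\pi)$ has length $l=2\vartheta\cot\vartheta$. It cuts off the area $\pi/2-S$, where $S=\vartheta+\cot\vartheta-\vartheta\cot^2\vartheta$.

We must show that $l^2-4+16S^2/\pi^2\ge0$. This quantity vanishes at $\vartheta=0$ and $\vartheta=\pi/2$, and its derivative with respect to $S$ is $32S/\pi^2-4\vartheta$. Moreover,

$$S'(\vartheta)=4\int_0^1\frac{\tau\arctan(\tau\tan\vartheta)}{\tan\vartheta}\,d\tau$$

is positive and decreasing, so $S/\vartheta$ decreases. The derivative therefore changes sign only once, from positive to negative. The claim follows.

*Step 2: a level set inequality, following* [16]. Let $a(t)=\langle1_{w>t}\rangle_B$ and $j(t)=\langle G(w)1_{w>t}\rangle_B\ge0$. These functions are absolutely continuous because $w$ is analytic, and $j'=Ga'$. The divergence theorem, the Cauchy–Schwarz inequality and Step 1 give

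$$-\mu\pi^2ja'\ge16\,a(1-a).$$

Multiply by $1+G=G'+D>0$ and integrate over $t>-q$. We have $\int jGa'=\int jj'=0$ and $-\int ja'=\frac12\int G'a(1-a)$. Since $\mu\pi^2/32<1+\varepsilon$ with $\varepsilon=0.0456$, we obtain

$$\int(D-\varepsilon G')\,a(1-a)\,dt\le0 .$$

The function $k=D\,1_{t>0}-\varepsilon(G')^+$ is at most $D-\varepsilon G'$. As $D/G'$ increases from $0$ to $\infty$ on $(0,\infty)$, there is $t_1>0$ such that $k\le0$ for $t<t_1$ and $k\ge0$ for $t>t_1$. Because $1-a$ is nondecreasing,

$$(1-a(t_1))\int ka\le\int ka(1-a)\le0 .$$

Here $a(t_1)<1$, since $w$ takes negative values. So $\int ka\le0$, which gives

$$
\int_0^\infty Da\,dt\le\varepsilon\int(G')^+a\,dt\le\varepsilon\langle G(w)+\gamma\rangle_B=\varepsilon\gamma . \tag{5.5}
$$

In the same way, $\int_0^\infty G'a\,dt\le\gamma$.

*Step 3.* We have $X=\int_0^\infty(Ds)'a\,dt$. For $w>0$, the definitions give

$$D'\le\ell+\frac{DG'}G,\qquad s'\le1-s,\qquad s\le w\le\frac s{1-s},\qquad \ell\le\frac{sG'}q .$$

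The first two inequalities and $G'\le1+G$ imply

$$(Ds)'\le\ell s+D(2-s)=1.95\,D+\ell\bigl(s+w(0.05-s)\bigr).$$

If $s\ge0.05$, the last term is at most $s^2(1.05-s)G'/q\le0.172\,G'/q$. If $s<0.05$, it is at most $0.003\,G'/q$. By (5.5) and (5.2),

$$X\le\gamma\Bigl(1.95\,\varepsilon+\frac{0.172}q\Bigr)\le0.089\,\gamma\,\frac{q+2}q\le0.089 .$$

Finally, $3.39\times1.178<4$. ∎

### 5.3. Symmetry of the solutions in the disc

We recall the Alexandrov–Bol inequality. Let $\omega\subset\mathbb R^2$ be a simply connected domain. Let $\Psi$ be continuous, with $-\Delta\Psi\le e^\Psi+\nu$ for a finite measure $\nu\ge0$. Then every $C^1$ Jordan domain $\omega'\Subset\omega$ satisfies

$$
\Bigl(\int_{\partial\omega'}e^{\Psi/2}\Bigr)^2\ge\frac12V(K-V),\qquad V=\int_{\omega'}e^\Psi,\quad K=8\pi-2\nu(\omega). \tag{5.6}
$$

See [7, §2] for smooth metrics. The version above follows by mollification.

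The next lemma is a variant of the sphere covering inequality [11] and of its dual and singular forms [10, 3].

**Lemma 5.3.** *Let $\omega$, $\Psi$ and $\nu$ be as above, with $\omega$ bounded. Let $\Psi,\tilde\Psi,h\in C(\bar\omega)$ with $h\in C^2(\omega)$. Assume that $h>0$ in $\omega$, $h=0$ on $\partial\omega$, $\nabla h\ne0$ a.e., and*

$$0\le\Psi-\tilde\Psi\le h,\qquad-\Delta h\le e^\Psi-e^{\tilde\Psi}.$$

*Then $\int_\omega(e^\Psi+e^{\tilde\Psi})+2\nu(\omega)\ge8\pi$.*

*Proof.* Let $V(t)$ and $\tilde V(t)$ be the integrals of $e^\Psi$ and $e^{\tilde\Psi}$ over $\{h>t\}$. They are absolutely continuous. Suppose that $V(0)+\tilde V(0)<K$.

For a regular value $t>0$, the set $\{h>t\}$ is bounded by finitely many Jordan curves, and $V(t)$ is a signed sum of the masses they enclose. The $K$-periodic extension of $x\mapsto\sqrt{x(K-x)}$ is even and subadditive. So (5.6) holds for $\{h>t\}$.

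Since $\int_{\{h=t\}}|\nabla h|\le V-\tilde V$, the Cauchy–Schwarz inequality gives

$$-2(V-\tilde V)V'\ge V(K-V).$$

We also have $-\tilde V'\ge-e^{-t}V'$ and $2\tilde V\le K$. Hence $\Pi=e^{-t}V(K-V)-\tilde V(K-\tilde V)$ satisfies

$$\Pi'\ge e^{-t}\bigl[-2(V-\tilde V)V'-V(K-V)\bigr]\ge0 .$$

As $\Pi$ vanishes for large $t$, we get $(V-\tilde V)(K-V-\tilde V)\le0$ at $t=0$. But $V(0)>\tilde V(0)$, because $h$ is not subharmonic. This is a contradiction. ∎

*End of the proof of Theorem 1.2.* Since $\psi'G\le C$, we have in $B$

$$
-\Delta\log\bigl(\mu C(w)\bigr)\le\mu C(w)+|\psi''(w)|\,|\nabla w|^2 . \tag{5.7}
$$

*Step 1: (M2) holds.* Otherwise, a first Dirichlet eigenfunction $z>0$ satisfies $-\Delta z\le\mu G'(w)z\le\mu C(w)z$. Apply Lemma 5.3 on $B$ with

$$h=\theta z,\qquad\tilde\Psi=\log(\mu C(w)),\qquad\Psi=\tilde\Psi+h,\qquad\nu=|\psi''(w)||\nabla w|^2dx .$$

Letting $\theta\to0^+$ and using (5.4), we get $\mu(1+X)\ge4$. This contradicts Lemma 5.2.

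*Step 2: if the derivative of $w$ normal to a diameter vanishes at one of its points, then $w$ is symmetric about that diameter.*

Extend $w$ to the Riemann sphere by $w(x)=w(x/|x|^2)$. The extension is $C^2$ and solves $-\Delta w=\mu\varrho\,G(w)$, where $\varrho=\min(1,|x|^{-4})$. Let $w^*$ be the reflection of $w$ in the line containing the diameter. Suppose that $h=w-w^*\not\equiv0$.

The function $h$ solves a linear equation with bounded potential. By the Hartman–Wintner theorem [12], its zero set is a finite graph, across whose arcs $h$ changes sign. A zero of order $n\geq2$ is a vertex of degree $2n$.

By assumption, $h$ has a zero of order at least $2$ on the line, so a nodal arc leaves the line there. All degrees are even, so this arc can be continued to a simple path returning to the line. The path divides a half-plane into two simply connected parts.

Each part contains a simply connected nodal domain. Indeed, a nodal domain with a hole surrounds another one, and there are only finitely many. Reflecting these two domains if necessary, we obtain disjoint simply connected components $\omega_1,\omega_2$ of $\{h>0\}$.

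Set $\Psi=\log(\mu\varrho\,C(w))$ and $\tilde\Psi=\log(\mu\varrho\,C(w^*))$. By (5.7), $-\Delta\Psi\le e^\Psi+\nu$, where

$$\nu=|\psi''(w)||\nabla w|^2dx+4\,\mathcal H^1|_{\partial B}.$$

By (5.3), the two inequalities required in Lemma 5.3 hold on $\omega_i$. Also $\nabla h\ne0$ a.e., since $h$ is analytic off $\partial B$. The hypotheses are conformally invariant, so we may apply the lemma after mapping the half-plane containing $\omega_i$ onto a disc.

The set $\{h>0\}$ is disjoint from its reflection, so it contains at most half of $\partial B$. Adding the two resulting inequalities and using (5.4), we obtain

$$16\pi\le2\mu\pi+2\,(2\mu\pi X+4\pi).$$

This says that $\mu(1+2X)\ge4$, which contradicts Lemma 5.2.

*Step 3: (M1) holds after a rotation.* If $\nabla w(0)=0$, then $w$ is radial by Step 2. In that case $\partial_{x_1}w$ is a nontrivial solution of $Lz=0$ vanishing on $\partial B$, contrary to (M2).

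We may thus assume that $\nabla w(0)$ is a positive multiple of $e_1$. By Step 2, $w$ is symmetric about the $x_1$-axis. It cannot be symmetric about any other diameter, because such a diameter would be parallel to $\nabla w(0)$. By Step 2 again, the angular derivative of $w$ does not vanish off the axis. Its sign near the origin shows that $u_y>0$ there.

Thus $u$ is monotone, which contradicts Proposition 4.3. ∎

## 6. The first bifurcation and open questions

### 6.1. Proof of Corollary 1.3

In any dimension, $w=(p-1)(u-1)$ solves $-\Delta w=\mu G(w)$, where

$$G(w)=w+\tfrac12w^2+\tfrac\tau6w^3+O(w^4),\qquad\tau=\frac{p-3}{p-1}.$$

Among functions of $(r,y)$, the eigenvalue $\lambda_2$ is simple. The Crandall–Rabinowitz theorem, recalled in [6, Proposition 3.1], shows that the nontrivial solutions near $(\lambda_2,0)$ form a smooth curve

$$w_\varepsilon=\varepsilon\varphi+\varepsilon^2\zeta+O(\varepsilon^3),\qquad\mu_\varepsilon=\lambda_2+d(p)\,\varepsilon^2+O(\varepsilon^4).$$

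Changing the sign of $\varepsilon$ amounts to a reflection. The function $\zeta$ is the even Neumann solution of $(-\Delta-\lambda_2)\zeta=\lambda_2\varphi^2/2$, and

$$d(p)\int_B\varphi^2=-\lambda_2\int_B\Bigl(\varphi^2\zeta+\frac\tau6\varphi^4\Bigr).$$

As $\zeta$ does not depend on $p$, the function $d$ is strictly decreasing.

At $\mu=\lambda_2$, the energy of $\varepsilon\varphi+\varepsilon^2\zeta$, measured from that of $w=0$, is $\frac14d(p)\,\varepsilon^4\int_B\varphi^2+O(\varepsilon^5)$. This function solves the equation up to $O(\varepsilon^3)$. So multiplying the corresponding $u$ by the factor that maximizes the energy changes the energy by only $O(\varepsilon^6)$. Theorem 1.1 therefore implies $d(p)\ge0$ for all admissible $p$. Consequently $d(p)>0$ for all subcritical $p$.

Least energy solutions are axially symmetric [17]. For subcritical $p$, they are precompact in $C^{2,\alpha}(\bar B)$ as $\mu\downarrow\lambda_2$, and by Theorem 1.1 they converge to $1$. After a rotation they therefore lie on the curve above. Since $\mu_\varepsilon$ is strictly increasing for small $\varepsilon>0$, uniqueness follows. ∎

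### 6.2. Open questions

Two parts of [6, Conjecture 6.1] are not settled here.

The first is uniqueness among all positive solutions outside the range of Theorem 1.2, notably for $N=3$ and $3<p<6$. By Proposition 4.3, it would suffice in that case to show that every nonconstant solution with $\mu\le\lambda_2$ is monotone after a rotation.

The second is whether the least energy solutions stay on the first branch for all $\mu>\lambda_2$.
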